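\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{First passage percolation and volume growth:\\
a sharp law for the least possible fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of an arbitrary graph of bounded degree independent passage
times with a common density. Take two vertices at distance $n$, and let $V$ be
the number of vertices within distance $n$ of the first. We prove that the
passage time between them fluctuates on a scale of at least
$\exp(c\log^2n/\log V)$, where $c>0$ is an absolute constant. No symmetry,
planarity or moment condition is needed. We also construct graphs which attain
this bound, apart from the value of $c$, for all $n$ and $V\geq 10n$. Bounded
fluctuations are therefore possible precisely when $\log V$ is at least of
order $\log^2n$. On a graph with polynomial growth of degree $d$ the fluctuation
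exponent is at least of order $1/d$, which is the order predicted for
${\bf Z}^d$. On every such graph, neighbouring branches of the Richardson tree
of infection merge at a polynomial rate.
\end{abstract}

\section{Introduction and statements of results}

Let $G$ be a connected graph, finite or infinite, whose degrees are at most
$D$. The time needed to cross an edge $e$ is $a_e+\tau_e$, where the $a_e\geq 0$
are arbitrary fixed numbers and the $\tau_e\geq 0$ are i.i.d.\ with a density
$f$. Standard first passage percolation is the case $a_e=0$. If moreover the
$\tau_e$ are mean one exponentials, we have the Richardson model \cite{R}. For
vertices $x$ and $y$, write $T(x,y)$ for the least total time of a path from $x$
to $y$. Almost surely it is attained by a unique path, the {\bf geodesic}
$\gamma(x,y)$, whose number of edges we denote by $|\gamma(x,y)|$. The word
distance will always mean graph distance.

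On ${\bf Z}^d$, the first order behaviour of $T$ is given by the shape theorem;
see \cite{ADH}. The size of the fluctuations is much less well understood.
Under moment conditions, the variance of the passage time over distance $n$ is
at most of order $n/\log n$ \cite{BKS,ADH}. In the plane it is at least of order
$\log n$, by work of Pemantle and Peres \cite{PP} and of Newman and Piza
\cite{NP}, later extended in \cite{BC,DHHX}. Newman and Piza also obtained a
power of $n$ in directions where the planar limit shape is curved. For $d\geq3$,
the best published lower bound that we know of is the constant one of Kesten
\cite{K}, although Zhang \cite{Z} has shown that the shape as a whole fluctuates
at least logarithmically. Physicists have long disagreed over whether the
fluctuation exponent vanishes above some critical dimension. L\"assig \cite{L}
argued for such a dimension, while Castellano et al.\ \cite{CGMMP} predicted
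that the exponent decays no faster than $1/d$. The simulations of Oliveira
\cite{O} support decay of order $1/d$. On certain graphs of fast growth the
fluctuations do stay bounded, as Benjamini and Zeitouni \cite{BZ} proved.

We ask how much room a graph must have in order to suppress the fluctuations.
Up to a constant in the exponent, the answer depends only on the number
\[
\Phi(n,V)=\frac{\log^2n}{\log V}.
\]

\medskip\noindent
{\bf Theorem 1.1:} {\sl There is an absolute constant $c>0$, and a constant $C$
depending only on $D$ and $f$, such that the following holds. Let $n\geq2$, let
$\gamma=\gamma(x,y)$, and suppose that at most $V$ vertices lie within distance
$n$ of $x$. Let $s$ be a number, or more generally a random variable determined
by $\gamma$ and by the passage times of the edges other than the first $n$ edges
of $\gamma$. Then for all $u\geq1$,
\[
P\big(|\gamma|\geq n,\ |T(x,y)-s|\leq u\big)\leq Cu\,e^{-c\Phi(n,V)}.
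\]}

\noindent
The condition $|\gamma|\geq n$ is automatic when $x$ and $y$ are at distance at
least $n$. Our second theorem shows that $\Phi$ cannot be replaced by a function
of larger order, anywhere in the range $V\geq 10n$.

\medskip\noindent
{\bf Theorem 1.2:} {\sl There is an absolute constant $C$ such that, for all
$n\geq2$ and $V\geq10n$, some graph with at most $V$ vertices and degrees at most
$4$ has vertices $x,y$ at distance at least $n$ for which, in the Richardson
model,
\[
{\rm Var}\,T(x,y)\leq Ce^{C\Phi(n,V)}.
\]}

\noindent
Thus, if $v(n,V)$ is the least variance achieved by such graphs, then
$\log(2+v(n,V))$ lies between two constant multiples of $1+\Phi(n,V)$. In
particular, the volume needed for bounded fluctuations at distance $n$ is
$\exp(\Theta(\log^2n))$.

Under polynomial growth of degree $d$ we have $\Phi(n,V)\geq(\log n)/(2d)$ for
large $n$, and Theorem 1.1 takes the following form.

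\medskip\noindent
{\bf Corollary 1.3:} {\sl There is an absolute constant $c_1>0$ with the
following property. If $d\geq1$ and the balls of radius $r$ about $x$ have
$O(r^d)$ vertices, then for all large $n$ and all $y$ at distance at least $n$
from $x$,
\[
\sup_{s\in{\bf R}}P\big(|T(x,y)-s|\leq n^{c_1/d}\big)\leq n^{-c_1/d}
\quad\mbox{and}\quad {\rm Var}\,T(x,y)\geq n^{c_1/d}.
\]}

\noindent
On ${\bf Z}^d$ this is the bound of order $1/d$ predicted in \cite{CGMMP}, in
every direction. It applies equally to percolation clusters, to wedges and to
Cayley graphs of nilpotent groups. Since the $a_e$ are arbitrary, it also applies
to any random medium, however strongly dependent, to which an independent i.i.d.\
noise with a density has been added.

Letting $s$ be random in Theorem 1.1 gives information about geodesics. The
geodesics to a fixed vertex $y$ form a spanning tree $\Gamma_y$ rooted at $y$,
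the {\bf tree of infection}. H\"aggstr\"om and Pemantle \cite{HP} studied this
tree by way of two infections which start at vertices $x$ and $x'$ and compete
for space. At equal rates, $T(x,y)-T(x',y)$ is the margin by which the contest
for $y$ is decided. For the planar model, recent preprints settle their
conjecture on unequal rates \cite{AEK} and the strict convexity of the limit
shape \cite{OAI}. Coalescence of geodesics has also been studied mainly in the
plane; see \cite{LN,DH} and the quantitative results of \cite{DEP}. The next
statement needs no geometry.

\medskip\noindent
{\bf Corollary 1.4:} {\sl Suppose that the balls of radius $n\geq2$ about $x$ and
$x'$ have at most $V$ vertices each. Let $y$ be any vertex, let $u\geq1$, and let
$c,C$ be as in Theorem 1.1.
\begin{description}
\item{(i)} The probability that $x$ has an $n$th ancestor in $\Gamma_y$ which does
not lie on $\gamma(x',y)$ is at most $P(T(x,x')>u)+Cu\,e^{-c\Phi(n,V)}$.
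\item{(ii)} If $x$ and $x'$ are at distance at least $2n$, then for every real $s$,
\[
P\big(|T(x,y)-T(x',y)-s|\leq u\big)\leq2Cu\,e^{-c\Phi(n,V)}.
\]
\end{description}}

\noindent
For the Richardson model on a graph of polynomial growth, (i) says that the
branches through two neighbours merge within $n$ generations, except with
polynomially small probability. The bound is uniform in the root. Part (ii) says
that the advancing front is polynomially rough on all large scales.

To deduce the corollary, let $s'$ be the least time from $x'$ to $y$ among paths
avoiding the first $n$ edges of $\gamma(x,y)$. This is an admissible choice of $s$
in Theorem 1.1. On the event in (i) we have $s'=T(x',y)$, and therefore
$|T(x,y)-s'|\leq T(x,x')$. This gives (i). In (ii), one of the two geodesics must
travel at least $n$ edges before joining the other. If it is $\gamma(x,y)$, then
again $s'=T(x',y)$, and we apply the theorem with $s'+s$. The other case is
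symmetric. So {\bf Theorem 1.1 implies both corollaries}.

We will obtain Theorem 1.1 from a statement about finite sets. Call
$\Omega\subseteq\{0,1\}^N$ an {\bf interval set} if there are integers
$c_{uv}\geq0$ such that
\[
\Omega=\{\xi:\ \xi_{u+1}+\cdots+\xi_v\leq c_{uv}\mbox{ for all }0\leq u<v\leq N\}.
\]
Sets of this kind arise because a path is a geodesic precisely when each of its
stretches is faster than the best detour around that stretch. For
$1\leq t\leq N$, let $\Omega_t^-$ and $\Omega_t^+$ be the projections of $\Omega$
onto the first $t$ and the last $N-t$ coordinates. The ratio
\[
Q_t=\frac{|\Omega_t^-|\,|\Omega_t^+|}{|\Omega|}\geq1
\]
measures what is gained by cutting at $t$. In the application, a cut turns one
geodesic into two geodesics that meet at a vertex. That vertex determines both of
them, so $V$ bounds the expected total gain. This is the only place where the
volume enters. From now on, let $b=2^{25}$.

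\medskip\noindent
{\bf Proposition 1.5:} {\sl Let $N\geq b$ be a power of $b$, let $V\geq N$, and let
$Y$ be the number of ones in a uniformly chosen element of an interval set
$\Omega\subseteq\{0,1\}^N$. If $EY\geq N/32$ and $\frac1N\sum_{t=1}^NQ_t\leq V$,
then
\[
\max_jP(Y=j)\leq Ce^{-c\Phi(N,V)},
\]
where $c>0$ and $C$ are absolute constants.}

\medskip\noindent
The idea is as follows. If $Y$ is concentrated on the scale $1/\delta$, then its
mean hardly responds when the measure is tilted by $e^{-\delta Y}$. We double
$\delta$ repeatedly, passing each time to a subinterval which is short enough to
remain unresponsive. A step in which the length has to shrink by a factor $b^k$
turns out to lower $\log Q_t$ by an amount of order $k^2$. By the time $\delta$ is
of order one, the values of $k$ must add up to the order of $\log N$, whereas
their squares add up to at most the order of $\log V$. The number of doublings is
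then at least of order $\Phi(N,V)$.

Several ingredients have precedents. The quadratic cost $k^2$, proved in Lemmas
2.3 and 2.4, is a close relative of the $\log^2n$ lower bound for differentially
private counting \cite{BDL,HL}, which is also proved by descending a tree. We do
not use those results. The extraction of fair coins from a continuous variable
is a standard device; see \cite{AGKW}. So is the use of the four functions
theorem to prove discrete log-concavity; see \cite{HKS}. The graphs of Theorem
1.2 are bounded degree versions of the hierarchical lattices studied by Derrida
and Griffiths \cite{DG}.

Some natural questions are left open. We prove no upper bound on ${\bf Z}^d$
itself. The graphs of Theorem 1.2 have the required total volume, but some of
their small balls grow exponentially, so they do not show that $1/d$ is the true
order on the lattice. Our constant $c$ is extremely small, and it would be
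interesting to know the best one. Finally, some assumption on the passage time
distribution is necessary, since a large atom at its minimum can produce bounded
fluctuations already on ${\bf Z}^2$ (see \cite{NP}). We do not know whether
Theorem 1.1 holds for all singular continuous distributions.

Section 2 contains the proofs of Theorem 1.2, Proposition 1.5 and Theorem 1.1,
in that order. The first is independent of the other two, and most of the effort
goes into the second.

\section{Proofs}

{\bf Proof of Theorem 1.2:}
We use two operations on graphs with two terminals. The {\bf series} operation
takes two copies and identifies the second terminal of one with the first
terminal of the other. The {\bf parallel} operation takes two copies and two new
terminals, and joins each new terminal by an edge to the corresponding terminal
of each copy. Let $Z$ be minus the passage time between the terminals. The two
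operations replace $Z$ by
\[
Z+Z'\qquad\mbox{and}\qquad\max(Z-H,\,Z'-H')
\]
respectively. Here primes denote independent copies, and $H$ is an independent
sum of two mean one exponentials. Both operations preserve log-concavity of the
density. Indeed, convolution preserves it, and a log-concave density $F'$ has a
log-concave distribution function $F$, so that $2FF'$ is log-concave.

Write $Z\preceq Z^*$ if $Z$ has the law of $\varphi(Z^*)$ for some nondecreasing
1-Lipschitz function $\varphi$. This is the dispersive order. It implies
${\rm Var}\,Z\leq{\rm Var}\,Z^*$, and it is preserved by taking the maximum of two
independent copies. We also need a theorem of Lewis and Thompson \cite{LT} (see
also \cite[Section 3.B]{SS}): if $Z\preceq Z^*$, and $W$ is independent of both
and has a log-concave density, then
\begin{equation}\label{LT}
Z+W\preceq Z^*+W.
\end{equation}
Every variable below has a density which is continuous and positive on an open
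interval carrying all the mass. For such a variable, with distribution function
$F$, consider ${\rm logit}\,F=\log(F/(1-F))$. Its {\bf slope} $\kappa(v)$ is the
derivative of ${\rm logit}\,F$ at the point where ${\rm logit}\,F=v$. Comparing
quantile functions shows that $Z\preceq Z^*$ if and only if the slope of $Z$ is
everywhere at least that of $Z^*$. A standard logistic variable $L$ has slope $1$
and a log-concave density.

A direct integration gives $P(L+L'>z)=((z-1)e^z+1)/(e^z-1)^2$. Hence the slope of
$L+L'$ is positive, continuous and even, and it equals $1-O(1/|v|)$ at infinity.
We may therefore fix $A$ so that its reciprocal is at most $1+A/(|v|+8)$ for all
$v$. For $j\geq0$, let $R_j$ be a variable with slope
\[
\kappa_j(v)=\Big(1+\frac{A}{\max(v,0)+j/2+8}\Big)^{-1}.
\]
This function is nondecreasing and less than $1$. We have
\begin{equation}\label{ends}
L+L'\preceq R_0\qquad\mbox{and}\qquad R_k\preceq\Big(1+\frac{2A}{k+1}\Big)L.
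\end{equation}

We claim that there is an absolute $\sigma_0\geq1$ such that, for
$\sigma\geq\sigma_0$ and $W=H/\sigma$,
\begin{equation}\label{par}
\max(R_j-W,\,R_j'-W')\preceq R_{j+1}.
\end{equation}
Let $F$ be the distribution function of $R_j$. Fix $z$, and put $p=F(z)$, $q=1-p$
and $v={\rm logit}\,p$. Since $0\leq{\rm logit}\,F(z+W)-v\leq W$, we have
\[
0\leq F(z+W)-p\leq pq(e^W-1),\qquad 1-F(z+W)\geq qe^{-W}.
\]
Put $\tilde p=EF(z+W)=P(R_j-W\leq z)$ and $\tilde q=1-\tilde p$. If $\sigma_0$ is
large, the last display gives
\[
{\rm logit}\,\tilde p\leq v+{\textstyle\frac1{10}},\qquad
{\rm Var}\,F(z+W)\leq p^2q^2E(e^W-1)^2\leq\tilde p\tilde q^2/8.
\]
As $\kappa_j$ is nondecreasing, the density of $R_j-W$ at $z$ is at least
\[
\kappa_j(v)\,E\big[F(z+W)(1-F(z+W))\big]\geq
\kappa_j(v)\,\tilde p\tilde q\,(1-\tilde q/8).
\]
The maximum in (\ref{par}) has distribution function $\tilde p^2$ at $z$. Its
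logit $\hat v$ satisfies $\hat v\leq{\rm logit}\,\tilde p-\log2\leq v-\frac12$, and
its slope at $\hat v$ is at least
\[
\kappa_j(v)\,(1-\tilde q/8)\,\frac{2}{1+\tilde p}\geq\kappa_j(v)(1+\tilde q/4).
\]
If $\hat v\geq0$, this is at least $\kappa_j(\hat v+\frac12)=\kappa_{j+1}(\hat v)$.
If $\hat v<0$, then $\tilde q>\frac14$, and it is at least
$\frac{17}{16}\kappa_j(0)\geq\kappa_{j+1}(0)=\kappa_{j+1}(\hat v)$. This proves
(\ref{par}).

Let a {\bf round} consist of one series operation followed by $k$ parallel
operations. Suppose that before a round, $Z$ has a log-concave density and
$Z\preceq\sigma L$ with $\sigma\geq\sigma_0$. Two applications of (\ref{LT}),
together with (\ref{ends}), give $Z+Z'\preceq\sigma R_0$. By (\ref{LT}) and
(\ref{par}), each parallel operation raises the index of $R_j$ by one. So after
the round, $Z\preceq\sigma(1+\frac{2A}{k+1})L$.

Start with a single edge, for which $Z\preceq L\preceq\sigma_0L$. Perform
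$i=\lceil\log_2n\rceil$ rounds, with $k+1=\lfloor\log_2(V/5)/i\rfloor\geq1$. The
terminals never have degree above $2$, so all degrees are at most $4$. The final
terminals are at distance at least $2^i\geq n$. Each operation at most doubles
the quantity (number of edges)$\,+\,4$, so there are at most
$5\cdot2^{(k+1)i}\leq V$ vertices. The standard deviation of the passage time is
at most a constant times
\[
\exp\Big(\frac{2Ai}{k+1}\Big)\leq\exp\Big(\frac{4Ai^2}{\log_2(V/5)}\Big),
\]
and the theorem follows. $\Box$

\medskip
For Proposition 1.5 we need tilted measures. A {\bf system} of length $N$ is a
probability measure
\[
\nu(\xi)=e^{-\lambda Y(\xi)}/Z(\Omega,\lambda),\qquad\xi\in\Omega,
\]
where $\Omega\subseteq\{0,1\}^N$ is an interval set, $\lambda\geq0$, and
$Z(\Omega,\lambda)$ now denotes the normalizing sum. We write
$S_t=\xi_1+\cdots+\xi_t$, so that $Y=S_N$. Let $m(\nu)$ be the mean of $Y$, and let
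$\nu^\delta$ be the system with $\lambda$ replaced by $\lambda+\delta$. The mean
$m(\nu^\delta)$ is nonincreasing in $\delta$. Define
\[
Q_t(\nu)=\frac{Z(\Omega_t^-,\lambda)Z(\Omega_t^+,\lambda)}{Z(\Omega,\lambda)},
\qquad Q(\nu)=\frac1N\sum_{t=1}^NQ_t(\nu),
\]
and define the {\bf response}
\[
\rho_\delta(\nu)=\delta\,\big(m(\nu)-m(\nu^{2\delta})\big)\geq0.
\]
For an interval $B\subseteq\{1,\ldots,N\}$, let $\nu_B$ be the conditional law of
the coordinates in $B$ given all the others. It is a random system of length
$|B|$, whose cuts we index by $t\in B$. Note that an interval set is closed under
changing ones to zeros. Thus a vector belongs to $\Omega_t^-$ or $\Omega_t^+$ if
and only if its extension by zeros belongs to $\Omega$. In particular, the two
projections are interval sets.

\medskip\noindent
{\bf Lemma 2.1:} {\sl Every system $\nu$ has the following properties.
\begin{description}
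\item{(i)} The law of $Y$ is log-concave, and its support is an interval of
integers.
\item{(ii)} $E_\nu Q_t(\nu_B)\leq Q_t(\nu)$ whenever $t\in B$.
\item{(iii)} Let $\delta>0$ and $r_t=\log(Q_t(\nu)/Q_t(\nu^\delta))$. Then
$r_t\geq0$, and there is a number $\beta_t$ such that $X_t=\delta S_t-\beta_t$
satisfies
\[
E_{\nu^\delta}\,e^{X_t}\leq1,\qquad
E_{\nu^\delta}\,e^{-X_t/2}\leq e^{(r_t+\rho_\delta(\nu))/2}.
\]
\end{description}}

\noindent
{\bf Proof:} (i) Consider the integer sequences $(S_0,\ldots,S_N)$ with
$S_0\in\{0,1\}$, with steps in $\{0,1\}$, and with $S_v-S_u\leq c_{uv}$ for all
$u<v$. They form a distributive lattice under pointwise maximum and minimum. The
four functions theorem \cite{AD} gives
$|{\cal A}||{\cal B}|\leq|{\cal A}\vee{\cal B}||{\cal A}\wedge{\cal B}|$ for any two
subsets of such a lattice. Let $\cal A$ be given by $S_0=0$, $S_N=j+1$, and
$\cal B$ by $S_0=1$, $S_N=j$. Then all joins have $S_0=1$, $S_N=j+1$, and all meets
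have $S_0=0$, $S_N=j$. So the numbers $n_j=|\{\xi\in\Omega:Y=j\}|$ satisfy
$n_{j+1}n_{j-1}\leq n_j^2$. They have no internal zeros, since ones may be changed
to zeros. Tilting preserves both properties.

(ii) Let $\eta$ be a possible configuration outside $B$, and let $\Omega_\eta$ be
the set of its completions in $B$. Combining $\eta$ with an element of
$(\Omega_\eta)_t^-\times(\Omega_\eta)_t^+$ gives an element of
$\Omega_t^-\times\Omega_t^+$. Writing $|\eta|$ for the number of ones in $\eta$, we
get
\[
E_\nu Q_t(\nu_B)=\sum_\eta
\frac{e^{-\lambda|\eta|}Z((\Omega_\eta)_t^-,\lambda)Z((\Omega_\eta)_t^+,\lambda)}
{Z(\Omega,\lambda)}\leq Q_t(\nu).
\]

(iii) Describe $\Omega_t^-\times\Omega_t^+$ by the coordinates $U_u=|S_u-S_t|$,
$0\leq u\leq N$. Each constraint defining this set bounds a difference of two
coordinates, so the set is a finite distributive lattice. Since $Y=U_0+U_N$, the
probability measure on it proportional to $e^{-(\lambda+\delta)Y}$ is log-modular,
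and so satisfies the FKG inequality \cite{FKG}. The measure $\nu^\delta$ is
obtained by conditioning on the decreasing event that $U_u+U_v\leq c_{uv}$ for
all $u<t<v$. This conditioning cannot raise the mean of an increasing function of
$U_0=S_t$ and $U_N=Y-S_t$.

Let $z^-$, $z^+$ and $z$ be the ratios $Z(\cdot,\lambda)/Z(\cdot,\lambda+\delta)$
for $\Omega_t^-$, $\Omega_t^+$ and $\Omega$, so that $e^{r_t}=z^-z^+/z$. With $E$
denoting expectation under $\nu^\delta$, we have just shown that
\[
Ee^{\delta S_t}\leq z^-,\qquad Ee^{\delta(Y-S_t)}\leq z^+,\qquad
z=Ee^{\delta Y}\leq z^-z^+.
\]
Hence $r_t\geq0$, and the first bound holds with $\beta_t=\log z^-$. The derivative
of $\log Z(\Omega,\lambda)$ in $\lambda$ is minus the mean of $Y$, which gives
$z\leq e^{\delta m(\nu)}$ and $Ee^{-\delta Y}\leq e^{-\delta m(\nu^{2\delta})}$. By
the Cauchy--Schwarz inequality,
\[
\big(Ee^{-X_t/2}\big)^2\leq z^-\,Ee^{\delta(Y-S_t)}\,Ee^{-\delta Y}
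\leq e^{r_t}z\,e^{-\delta m(\nu^{2\delta})}\leq e^{r_t+\rho_\delta(\nu)}.
\quad\Box
\]

\medskip
The next lemma says that a steep lower tail forces a small response.

\medskip\noindent
{\bf Lemma 2.2:} {\sl Let $\nu$ be a system, let $v$ and $w\geq1$ be integers, and
let $k\geq2$. If $\nu(Y\leq v)\geq\frac12$ and $\nu(Y\leq v-w)\leq e^{-k}$, then
\[
m(\nu)-m(\nu^s)\leq10w\qquad\mbox{for }0\leq s\leq k/(8w).
\]}

\noindent
{\bf Proof:} Both tails of a log-concave law are log-concave. So for integers
$j\geq0$,
\[
\nu(Y\leq v-jw)\leq(2e^{-k})^j\leq e^{-jk/2},\qquad
\nu(Y>v+jw)\leq\frac12\Big(\frac{1/2}{1-e^{-2}}\Big)^j.
\]
The second bound gives $m(\nu)\leq v+1.25w$. By monotonicity, we may take
$s=k/(8w)$. The convex function $\psi(a)=\log E_\nu e^{a(v-Y)}$ satisfies
$\psi(s)\geq-\log2$, and the first bound gives
\[
e^{\psi(2s)}\leq\sum_{j\geq0}e^{(j+1)k/4}e^{-jk/2}\leq2.6\,e^{k/4}.
\]
Hence $v-m(\nu^s)=\psi'(s)\leq(k/4+\log5.2)/s\leq8.7w$. $\Box$

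\medskip
We now come to a deterministic rule for locating a downward jump in a sequence.
Let $k>24$ be an integer, let $h>0$, and put $g=12h/k$. Regard $1,\ldots,b^k$ as
the leaves, from left to right, of a $b$-ary tree of depth $k$. Given a real
sequence $X=(X(1),\ldots,X(b^k))$, let $M(A)$ be its maximum over the leaves below
a node $A$. A child $A'$ of $A$ is {\bf high} if $M(A')\geq M(A)-g$. It is
{\bf extreme} if it is the leftmost or the rightmost high child of $A$. Let
$A_0,A_1,\ldots,A_k$ be the path from the root to a leaf $i$. We say that $i$ is
{\bf exposed} in $X$ if at least $k/4$ of $A_1,\ldots,A_k$ are extreme.

\medskip\noindent
{\bf Lemma 2.3:} {\sl In any sequence, the fraction of exposed leaves is at most
$e^{-3k}$. Moreover, suppose that $\max X\leq h$, that $X(i)\geq-h$, and that $i$
is not exposed in $X$. Then $i$ is exposed in every sequence $X'$ such that
\[
X'(l)=X(l)\ \mbox{ for }l<i,\qquad X'(l)\leq X(l)-3g\ \mbox{ for }l>i.
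\]}

\noindent
{\bf Proof:} Each node has at most two extreme children. The fraction of exposed
leaves is therefore at most $2^k(2/b)^{k/4}=2^{-5k}\leq e^{-3k}$.

For the second statement, let $M_j^-$ be the maximum of $-2h$ and the values
$X(l)$ at leaves $l<i$ below $A_j$. Define $M_j^+$ likewise, using leaves $l>i$.
Both sequences are nonincreasing in $j$ and lie in $[-2h,h]$, so each has at most
$3h/g=k/4$ drops of size greater than $g$. Since $i$ is not exposed, there are
more than $k/4$ indices $j<k$ such that
\[
M_{j+1}^-\geq M_j^--g,\qquad M_{j+1}^+\geq M_j^+-g,\qquad
A_{j+1}\mbox{ is not extreme in }X.
\]
It suffices to show that for each such $j$, the node $A_{j+1}$ is extreme in $X'$.

Put $M=M(A_j)=\max(M_j^-,X(i),M_j^+)\geq-h$. The first two conditions show that
$A_{j+1}$ is high in $X$. It is not extreme, so it has a high sibling on its left,
and therefore $M_j^-\geq M-g$. In particular $M_{j+1}^-\geq-h-2g>-2h$, so both
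$M_j^-$ and $M_{j+1}^-$ are attained at leaves. In $X'$, every leaf below $A_j$ and
to the right of $i$ has value at most
\[
M-3g<M_j^--g.
\]
Writing $M'$ for maxima of $X'$, we deduce that $M'(A_j)=\max(M_j^-,X'(i))$, and
that no sibling to the right of $A_{j+1}$ is high in $X'$. On the other hand,
\[
M'(A_{j+1})\geq\max(M_{j+1}^-,X'(i))\geq M'(A_j)-g.
\]
So $A_{j+1}$ is the rightmost high child of $A_j$ in $X'$. $\Box$

\medskip
Put $\varepsilon=1/5000$ and $k_0=200000$. When $N=b^\ell$ and $0\leq k\leq\ell$,
divide $\{1,\ldots,N\}$ into $b^k$ consecutive intervals of equal length, called
the {\bf blocks of level $k$}. The following lemma says that a cheap cut lies, with
few exceptions, in a block of small response.

\medskip\noindent
{\bf Lemma 2.4:} {\sl Let $\nu$ be a system of length $b^\ell$, let
$0<\delta\leq2$, and let $k_0\leq k\leq\ell$. Put $\nu'=\nu^\delta$ and
$R=\rho_\delta(\nu)$, and put $r(B)=\min_{t\in B}r_t$, with $r_t$ as in Lemma
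2.1(iii). Choose a block $B$ of level $k$ uniformly, and independently choose
$\xi$ from $\nu'$. Then
\[
P\big(r(B)+R\leq\varepsilon k^2,\ \rho_{2\delta}(\nu'_B)>k\big)\leq9e^{-2k}.
\]}

\noindent
{\bf Proof:} In the $i$th block, fix a point $t_i$ at which $r_t$ is least, and set
$X(i)=X_{t_i}$. We apply Lemma 2.3 with $h=2\varepsilon k^2$, so that
$g=24\varepsilon k$.

Fix a block $B$, say the $i$th, such that $r(B)+R\leq\varepsilon k^2$. Let $\cal F$
be the event that $\max X>h$ or $X(i)<-h$, and let $\cal E$ be the event that $i$
is exposed. Since $\varepsilon k\geq40$, Lemma 2.1(iii) gives
\begin{equation}\label{range}
\nu'({\cal F})\leq b^ke^{-h}+e^{(\varepsilon k^2-h)/2}\leq2e^{-2k}.
\end{equation}
Let $\eta$ be the configuration outside $B$. We claim that
\begin{equation}\label{claim}
\nu'({\cal F}\mid\eta)\leq{\textstyle\frac14}\ \mbox{ and }\
\nu'({\cal E}\mid\eta)\leq e^{-k}\qquad\mbox{imply}\qquad
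\rho_{2\delta}(\nu'_B)\leq k.
\end{equation}
Let $Y_B$ be the number of ones in $B$. Among the completions of $\eta$ for which
neither $\cal F$ nor $\cal E$ occurs, choose one that maximizes $Y_B$, and call the
maximum $v$. These completions have conditional probability at least $\frac12$, so
$\nu'(Y_B\leq v\mid\eta)\geq\frac12$.

Given $\eta$, the values $X(l)$ with $l<i$ are fixed, and each $X(l)$ with $l>i$ is
a constant plus $\delta Y_B$. Put $w=\lceil3g/\delta\rceil$. By Lemma 2.3, applied
with $X$ coming from the chosen completion, every completion with $Y_B\leq v-w$
belongs to $\cal E$. Thus $\nu'(Y_B\leq v-w\mid\eta)\leq e^{-k}$. Now
$\delta w\leq72\varepsilon k+2\leq k/32$, so Lemma 2.2 applies to $\nu'_B$ with
$s=4\delta$. It yields $\rho_{2\delta}(\nu'_B)\leq20\delta w\leq k$, which proves
(\ref{claim}).

By (\ref{range}), (\ref{claim}) and Markov's inequality,
\[
\nu'\big(\rho_{2\delta}(\nu'_B)>k\big)\leq8e^{-2k}+e^k\,\nu'(i\mbox{ is exposed}).
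\]
Sum this over the blocks with $r(B)+R\leq\varepsilon k^2$, divide by $b^k$, and use
the first statement of Lemma 2.3. $\Box$

\medskip\noindent
{\bf Proof of Proposition 1.5:}
Fix $\alpha\in(0,\frac14]$. Put $u_k=1$ for $0\leq k\leq k_0$, and
\[
u_k=e^{-\alpha\varepsilon(k-1)^2}+9e^{-3(k-1)/2}\qquad\mbox{for }k>k_0.
\]
Set $K=1/\alpha+\sum_{k\geq0}e^{k/2}u_k$. Completing the square shows that
$2\leq K\leq e^{C_0/\alpha}$ for an absolute constant $C_0$. We will show that for
every $j\geq0$, and every system $\nu$ of any length $N=b^\ell$ with $\ell\geq0$,
\begin{equation}\label{main}
\frac{m(\nu)}N\leq e^{-8}+K^{j+1}\big(Q(\nu)\,e^{\rho_\delta(\nu)}\big)^\alpha
e^{-\ell/4},\qquad\mbox{where }\delta=2^{2-j}.
\end{equation}

The proof is by induction on $j$. Write $R=\rho_\delta(\nu)$ and
$W=(Q(\nu)e^R)^\alpha$. Since $W\geq\alpha R$, we have
\begin{equation}\label{loss}
\frac{m(\nu)-m(\nu^{2\delta})}N=\frac R{\delta N}\leq
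\frac{K^j}\alpha\,We^{-\ell/4}.
\end{equation}
If $j=0$, then $2\delta=8$. Changing a one to a zero multiplies the weight under
$\nu^8$ by at least $e^8$, so $m(\nu^8)\leq e^{-8}N$, and (\ref{main}) follows from
(\ref{loss}).

Now let $j\geq1$, and use the notation of Lemma 2.4. Choose $\xi$ from
$\nu'=\nu^\delta$, and independently choose $t$ uniformly from $\{1,\ldots,N\}$.
Let $B_k$ be the block of level $k$ that contains $t$, and put
$\nu_k=\nu'_{B_k}$. As $k$ increases, the pair consisting of $B_k$ and the
configuration outside $B_k$ generates a filtration. The conditional mean of
$\xi_t$ in this filtration is the martingale
\[
\mu_k=m(\nu_k)/|B_k|,\qquad0\leq k\leq\ell.
\]
Let $k^*$ be the first $k$ with $k_0\leq k\leq\ell$ and
$\rho_{2\delta}(\nu_k)\leq k$. If there is none, let $k^*=\ell+1$. We define $B_k$,
$\nu_k$ and $\mu_k$ at $k=\ell+1$ to be the same as at $k=\ell$. Then $k^*$ is a
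stopping time, so $m(\nu')/N=E\mu_{k^*}$. On the event $\{k^*=k\}$ we have
\begin{equation}\label{stop}
\mu_k\leq e^{-8}+K^jQ(\nu_k)^\alpha e^{k/2}e^{-\ell/4}.
\end{equation}
For $k\leq\ell$, this follows from the induction hypothesis for $\nu_k$, which has
length $b^{\ell-k}$. For $k=\ell+1$ it holds because $\mu_k\leq1$.

Next we claim that
\begin{equation}\label{tail}
E\big[Q(\nu_k)^\alpha;\ k^*\geq k\big]\leq Wu_k,\qquad0\leq k\leq\ell+1.
\end{equation}
For a fixed block $B$ and a cut $t'\in B$, Lemma 2.1(ii) gives
$EQ_{t'}(\nu'_B)\leq Q_{t'}(\nu')\leq e^{-r(B)}Q_{t'}(\nu)$. Averaging over $t'$ and
$B$, we get
\begin{equation}\label{super}
E\big[Q(\nu_k)\,e^{r(B_k)}\big]\leq Q(\nu).
\end{equation}
As $r(B_k)\geq0$, this and Jensen's inequality give (\ref{tail}) for $k\leq k_0$.
For $k>k_0$, let $\cal H$ be the event that
$r(B_{k-1})+R\leq\varepsilon(k-1)^2$. If $k^*\geq k$, then
$\rho_{2\delta}(\nu_{k-1})>k-1$. By Lemma 2.4, (\ref{super}) and H\"older's
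inequality,
\[
E\big[Q(\nu_k)^\alpha;\ k^*\geq k,\ {\cal H}\big]\leq
Q(\nu)^\alpha\big(9e^{-2(k-1)}\big)^{1-\alpha}\leq9We^{-3(k-1)/2}.
\]
Outside $\cal H$ we have $r(B_k)\geq r(B_{k-1})>\varepsilon(k-1)^2-R$. So by
(\ref{super}) and Jensen's inequality,
\[
E\big[Q(\nu_k)^\alpha;\ {\cal H}^c\big]\leq
\big(Q(\nu)\,e^{R-\varepsilon(k-1)^2}\big)^\alpha=We^{-\alpha\varepsilon(k-1)^2}.
\]
This proves (\ref{tail}). Together with (\ref{stop}), it gives
\[
\frac{m(\nu^{2\delta})}N\leq\frac{m(\nu')}N\leq
e^{-8}+K^jWe^{-\ell/4}\sum_{k\geq0}e^{k/2}u_k.
\]
Adding (\ref{loss}) completes the induction.

It remains to apply (\ref{main}) to the uniform measure $\nu$ of the proposition.
Let $p=\max_iP(Y=i)$, and let $i_0$ be a value at which this maximum is attained.
By log-concavity, both $P(Y\geq i_0+i)$ and $P(Y\leq i_0-i)$ are at most $(1-p)^i$.
So Lemma 2.2 applies with
\[
v=i_0+\lceil1/p\rceil,\qquad w=3\lceil1/p\rceil\leq6/p,\qquad k=2.
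\]
It gives $m(\nu)-m(\nu^s)\leq60/p$ for $s\leq p/24$. Choose $j$ so that
$\delta=2^{2-j}$ lies in $(p/96,p/48]$. Then $\rho_\delta(\nu)\leq2$. Take
$\alpha=\ell/(8\log V)$, which is at most $\frac14$ because $V\geq N=b^\ell$. Now
(\ref{main}) gives
\[
{\textstyle\frac1{32}}-e^{-8}\leq
\exp\Big(\frac{C_0(j+1)}\alpha+\frac12-\frac\ell8\Big).
\]
Hence $j+1\geq\alpha(\ell/8-5)/C_0\geq c\,\Phi(N,V)-C$ for absolute constants $c>0$
and $C$. Since $p<384\cdot2^{-j}$, the proposition follows. $\Box$

\medskip\noindent
{\bf Proof of Theorem 1.1:}
We may assume that $V>n$, since otherwise $|\gamma|\geq n$ is impossible. Then
$\Phi(n,V)\leq\log n$, so we may also assume that $n\geq b^2$. Let $N$ be the
largest power of $b$ not exceeding $n$. Then $N\geq\sqrt n$, and
$\Phi(N,V)\geq\Phi(n,V)/4$.

We begin by finding fair coins inside the passage times. Extend $f$ by zero to the
negative axis, and choose $\theta>0$ so small that
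\[
\int|f(z)-f(z-\theta)|\,dz\leq{\textstyle\frac12}(4D)^{-2}.
\]
Put $f_0(z)=\frac12\min(f(z),f(z+\theta))$, and note that
$f_0(z)+f_0(z-\theta)\leq f(z)$. We may therefore write, independently for
different edges,
\[
\tau_e=\tau_e^0+\theta\xi_e
\]
in the following way. The edge is {\bf marked} with probability $2\int f_0$. If it
is marked, then $\tau_e^0$ has density proportional to $f_0$, and
$\xi_e\in\{0,1\}$ is an independent fair coin. If it is not, then $\xi_e=0$, and
$\tau_e^0$ has density proportional to $f(z)-f_0(z)-f_0(z-\theta)$.

Let $\pi$ be a self-avoiding path from $x$ to $y$ with at least $n$ edges, and with
vertices $\pi_0,\pi_1,\ldots$\,. Let $\zeta_\pi$ consist of all the marks, all the
$\tau_e^0$, and all the $\xi_e$ except those on the first $N$ edges of $\pi$. Given
$\zeta_\pi$, the vector $\xi^\pi$ of these $N$ remaining variables is uniform among
the vectors in $\{0,1\}^N$ that vanish on unmarked edges. Let $\Omega(\pi)$ be the
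set of such vectors which make $\pi$ strictly faster than every other
self-avoiding path from $x$ to $y$. This set is determined by $\zeta_\pi$.

We claim that $\Omega(\pi)$ is either empty or an interval set. For this it is
enough to see that $\pi$ is strictly fastest if and only if, for all $u<v$, its
stretch from $\pi_u$ to $\pi_v$ is strictly faster than every path between these
vertices that uses no edge of $\pi$. Indeed, given $\zeta_\pi$, each of these
conditions is an upper bound on a sum of consecutive coordinates of $\xi^\pi$. So
is the requirement that a coordinate vanish. The conditions are necessary, as one
sees by substituting a detour and erasing loops. For sufficiency, let $T_u$ be the
time along $\pi$ from $x$ to $\pi_u$. Any other self-avoiding path from $x$ to $y$
splits into edges of $\pi$ and at least one detour that uses no edge of $\pi$. A
piece from $\pi_u$ to $\pi_v$ takes time at least $|T_v-T_u|$, with strict
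inequality for a detour. Summing over the pieces proves the claim.

From here on we work on the event $\{|\gamma|\geq n\}$. Let $\cal G$ be the
$\sigma$-field generated by $\gamma$ and $\zeta_\gamma$, and let $Y$ be the number
of ones in $\xi^\gamma$. Given $\cal G$, the vector $\xi^\gamma$ is uniform on
$\Omega(\gamma)$. Both $s$ and $T(x,y)-\theta Y$ are $\cal G$-measurable. We now
check that $\Omega(\gamma)$ is very likely to satisfy the two hypotheses of
Proposition 1.5.

For the first hypothesis, call an edge {\bf good} if
$f(\tau_e-\theta)\geq f(\tau_e)/2>0$. By the choice of $\theta$, an edge fails to be
good with probability at most $(4D)^{-2}$. The probability that some self-avoiding
path of $N$ edges from $x$ has fewer than $N/2$ good edges is therefore at most
\[
D^N2^N(4D)^{-N}=2^{-N}.
\]
Given all the passage times, $\gamma$ is determined and the $\xi_e$ are
independent. On a good edge, $\xi_e=1$ with conditional probability
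$f_0(\tau_e-\theta)/f(\tau_e)\geq\frac14$. A Chernoff bound now gives
$P(|\gamma|\geq n,\ Y<N/16)\leq2e^{-N/64}$. If $E[Y\mid{\cal G}]<N/32$, then
$Y<N/16$ has conditional probability at least $\frac12$. Hence
\begin{equation}\label{mass}
P\big(|\gamma|\geq n,\ E[Y\mid{\cal G}]<N/32\big)\leq4e^{-N/64}.
\end{equation}

For the second hypothesis, write $Q_t(\pi)$ for the ratio $Q_t$ of the set
$\Omega(\pi)$. Conditioning on $\zeta_\pi$ gives
\begin{equation}\label{cut}
E\big[Q_t(\pi);\ \gamma=\pi\big]=
P\big(\xi^\pi\in\Omega(\pi)_t^-\times\Omega(\pi)_t^+\big).
\end{equation}
Suppose that the event on the right occurs. If we set coordinates $t+1,\ldots,N$ of
$\xi^\pi$ to zero, then $\pi$ becomes strictly fastest, and so does its initial
part from $x$ to $\pi_t$. Restoring those coordinates does not affect this initial
part, and can only slow down its competitors. So the initial part is
$\gamma(x,\pi_t)$ for the actual passage times. In the same way, the rest of $\pi$
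is $\gamma(\pi_t,y)$.

It follows that, for each vertex $z$, the events on the right of (\ref{cut}) are
disjoint as $(\pi,t)$ ranges over the pairs with $\pi_t=z$. Only vertices within
distance $N$ of $x$ can occur as $z$. Summing (\ref{cut}) over $\pi$ and over
$1\leq t\leq N$ therefore gives at most $V$. By Markov's inequality,
\begin{equation}\label{cheap}
P\Big(|\gamma|\geq n,\ \frac1N\sum_{t=1}^NQ_t(\gamma)>V\Big)\leq\frac1N.
\end{equation}

Outside the $\cal G$-measurable events in (\ref{mass}) and (\ref{cheap}),
Proposition 1.5 applies to the conditional law of $Y$. Given $\cal G$, at most
$2u/\theta+1$ values of $Y$ are compatible with $|T(x,y)-s|\leq u$. With $c$ and $C$
as in that proposition, we conclude that
\[
P\big(|\gamma|\geq n,\ |T(x,y)-s|\leq u\big)\leq
\Big(\frac{2u}\theta+1\Big)Ce^{-c\Phi(n,V)/4}+4e^{-N/64}+\frac1N.
\]
Since $N\geq\sqrt n\geq e^{\Phi(n,V)/2}$, the last two terms are at most a constant
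times $e^{-\Phi(n,V)/2}$. As $\theta$ depends only on $D$ and $f$, the theorem is
proved. $\Box$

\end{document}
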